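# Large deviations of random matrix products beyond the spectral gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a compactly supported, strongly irreducible and proximal law on $\mathrm{SL}_2(\mathbb R)$, we prove that the moment Lyapunov function is analytic except at one possible freezing point. This was conjectured by Rush. We obtain exact Bahadur–Rao asymptotics for the norm and the spectral radius, in both tails, on the whole range where the rate function is strictly convex. The same asymptotics hold for upper tails in every dimension. We also disprove Sert's conjecture on eigenvalues: for every $d\ge3$, there is a finitely supported Zariski dense random walk on $\mathrm{SL}_d(\mathbb R)$ whose Jordan projection satisfies no large deviation principle.

## 1. Introduction

Let $\mu$ be a probability measure on $\mathrm{GL}_d(\mathbb R)$, $d\ge2$, with compact support $S$. Let $G_n=g_1\cdots g_n$ be a product of independent matrices of law $\mu$. Write $\|\cdot\|$ for the Euclidean operator norm and $\rho$ for the spectral radius.

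We call $\mu$ *SIP* if the semigroup generated by $S$ preserves no finite union of proper nonzero subspaces (strong irreducibility) and contains a matrix with a simple eigenvalue of strictly largest modulus (proximality). Put
$$\Lambda(s)=\lim_n\frac1n\log\mathbb E\|G_n\|^s,\qquad I(q)=\sup_{s\in\mathbb R}\,(sq-\Lambda(s)).$$

### 1.1. Previous results

**Precise asymptotics.** Following Le Page [LP] and Guivarc'h–Le Page [GL], Buraczewski and Mentemeier [BM] proved a Bahadur–Rao theorem for $|G_nx|$ at levels $q=\Lambda'(s)$, $s>0$. Xiao, Grama and Liu obtained exact asymptotics for $|G_nx|$ [XGL1] and for matrix coefficients [XGL2]. Their range is $s>0$, together with negative $s$ sufficiently close to $0$. All these results use a spectral gap for a transfer operator on projective space.

**Negative $s$.** For $\mathrm{SL}_2(\mathbb R)$, Rush [Ru] determined the range $(t_c,\infty)$ in which that spectral gap holds. Always $t_c\ge-1$. On the other hand, $\Lambda$ may *freeze*, that is, be constant on a half-line. In the example of Mohammadpour and Quas [MQ] this happens at $-2$.

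Rush conjectured that $\Lambda$ is analytic except at the freezing point [Ru, Conjecture 1.2], and asked whether it is differentiable there [Ru, Question 1.4]. For $\mathrm{GL}_d(\mathbb R)$, with SIP in the exterior powers $1,\dots,d-1$, he conjectured at most $d-1$ singular points [Ru, Conjecture 1.3].

**Large deviation principles.** Sert [Se] proved a large deviation principle (LDP) for the singular values of Zariski dense walks. For $\frac1n\log\|G_n\|$ the rate function is $I$. He asked whether the rate function is strictly convex. He also conjectured an LDP for the *Jordan projection* $\lambda(G_n)$, the ordered vector of logarithms of moduli of eigenvalues [Se, Conjecture 6.2]. Boulanger, Mathieu, Sert and Sisto [BMSS] proved this for finitely supported walks in rank one.

### 1.2. New results

Call $s\in\mathbb R$ **regular** if the following hold.

1. $\Lambda$ is analytic near $s$, and $\Lambda''(s)>0$.
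2. For some $C_s,c>0$,
$$\mathbb E\|G_n\|^s=C_se^{n\Lambda(s)}(1+O(e^{-cn})),\qquad \mathbb E\rho(G_n)^s=e^{n\Lambda(s)}(1+O(e^{-cn})).$$
3. If $s\ne0$ and $q=\Lambda'(s)$, then
$$\mathbb P\big(s\log\|G_n\|\ge snq\big)\sim\frac{C_s\,e^{-nI(q)}}{|s|\sqrt{2\pi n\Lambda''(s)}},\qquad
\mathbb P\big(s\log\rho(G_n)\ge snq\big)\sim\frac{e^{-nI(q)}}{|s|\sqrt{2\pi n\Lambda''(s)}}. \tag{1.1}$$

These are upper tails for $s>0$ and lower tails for $s<0$. The formula for $\rho$ is exactly the scalar Bahadur–Rao formula.

On $\mathrm{SL}_2(\mathbb R)$ the convex function $\Lambda$ is nondecreasing. Define
$$s_c=\inf\{s:\Lambda(s)>\inf\Lambda\}\ge-\infty,\qquad q_c=\Lambda'(s_c+),\qquad q_+=\Lambda'(+\infty).$$

**Theorem A.** *Let $\mu$ be a compactly supported SIP measure on $\mathrm{SL}_2(\mathbb R)$. Then $s_c<0$, and every $s>s_c$ is regular.*

Since $\Lambda$ is constant on $(-\infty,s_c]$, this proves Rush's first conjecture. By Legendre duality, $I$ is analytic and strictly convex on $(q_c,q_+)$. If $s_c=-\infty$, this interval is the whole interior of $\{I<\infty\}$. Otherwise the remaining part of $I$ is affine:
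$$I(q)=s_cq-\Lambda(s_c)\qquad(0\le q\le q_c).$$

**Theorem B.** *Let $\mu$ be a compactly supported SIP measure on $\mathrm{GL}_d(\mathbb R)$. There is $s_0>0$ such that every $s>-s_0$ is regular.*

In Theorem B, property 1 was known. The contribution is the exact asymptotics for the norm and the spectral radius.

The next result shows that Theorem A is sharp.

**Theorem C.**

*(a) There is a two-point SIP measure on $\mathrm{SL}_2(\mathbb Z)$ with $s_c>-\infty$ and $q_c>0$.*

*(b) In Theorem A, if $s_c>-\infty$, then (1.1) fails for the norm at almost every $q\in(0,q_c)$, in the sense that*
$$\liminf_n\sqrt n\,e^{nI(q)}\,\mathbb P(\log\|G_n\|\le nq)=0.$$

*(c) For finitely supported SIP measures on $\mathrm{GL}_2(\mathbb R)$, the number of points where $\Lambda$ is not analytic can be arbitrarily large.*

Part (a) answers the questions of Sert and Rush in the negative. Part (c) disproves Rush's second conjecture as stated.

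**Theorem D.**

*(a) For every $d\ge3$ there is a finitely supported measure on $\mathrm{SL}_d(\mathbb R)$, generating a Zariski dense semigroup, for which $\frac1n\lambda(G_n)$ satisfies no LDP, with any rate function.*

*(b) There is a finitely supported SIP measure on $\mathrm{SL}_4(\mathbb Z)$ for which $\frac1n\log\rho(G_n)$ satisfies no LDP.*

These variables are bounded, so the weak LDP fails too. Together with [BMSS], this shows that Sert's conjecture for finitely supported walks on $\mathrm{SL}_d(\mathbb R)$ holds exactly when $d=2$.

We do not treat unbounded supports, or the far lower tail of the norm when $d\ge3$.

### 1.3. Method

We factor words uniquely into *bridges*, which all contract one fixed cone. The main estimate is a *mass gap*: words with no such factorization have exponentially small tilted weight. A transfer operator indexed by bridges then replaces the projective one.

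This scheme comes from Ornstein–Zernike theory, in particular Kesten's irreducible bridges [Ke] and the work of Ioffe and Velenik on polymers [IV]. A renewal structure for untilted walks on surface groups appears in [HMM].

Sections 2–4 prove Theorems A and B. Section 5 proves Theorem C. Section 6, which is independent of the rest, proves Theorem D. Constants $c,C>0$ may change from line to line.

## 2. Bridges

### 2.1. Notation

Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values, and put
$$\gamma(g)=\log\frac{\sigma_1(g)}{\sigma_2(g)}=2\log\|g\|-\log\|\wedge^2g\|.$$
Let $U(g)$ be a top left singular line. The distance between two lines is the sine of their angle. We use three standard inequalities:
$$\gamma(h_1\cdots h_k)\ge\sum_i\gamma(h_i)-2\log\frac{\prod_i\|h_i\|}{\|h_1\cdots h_k\|}, \tag{2.1}$$
$$|\gamma(gh)-\gamma(g)|,\ \ |\gamma(hg)-\gamma(g)|\le\log(\|h\|\|h^{-1}\|), \tag{2.2}$$
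$$\operatorname{dist}(U(gh),U(g))\le\|h\|\|h^{-1}\|e^{-\gamma(g)}. \tag{2.3}$$
For (2.3), let $P$ be the orthogonal projection onto $U(g)^\perp$. The distance is at most $\|Pgh\|/\|gh\|$, while $\|Pgh\|\le\sigma_2(g)\|h\|$ and $\|gh\|\ge\sigma_1(g)/\|h^{-1}\|$.

Put $K=\max_{g\in S}\log(\|g\|\|g^{-1}\|)$.

Give each letter an independent uniform *label* in $\{0,1\}$. A *word* is a finite sequence of labelled elements of $S$, and $dw$ is the sum over all lengths of the product probability measures. Matrix functions of a word refer to its product. We write $|w|$ for the length and $w[i,j]$ for the subword of letters $i+1,\dots,j$. For a fixed real $s$, define the weights
$$W(w)=\|w\|^se^{-|w|\Lambda(s)},\qquad W^\circ(w)=\rho(w)^se^{-|w|\Lambda(s)}.$$

Fix an unlabelled word $a$ whose product is proximal, with dominant eigenvalue $\alpha>0$. Choose a column $e$ and a row $\varphi$ with $ae=\alpha e$, $\varphi a=\alpha\varphi$ and $\varphi e=1$. Then $\alpha^{-j}a^j\to e\varphi$, and $\gamma(a^j)\ge2\varepsilon_0|a^j|-C$ for some $\varepsilon_0>0$.

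### 2.2. Unique factorization

We choose parameters in the following order: $\varepsilon\in(0,\varepsilon_0]$ and $R>0$; then a large integer $N$, with $L=N|a|\ge R/\varepsilon$; then a small neighbourhood $\mathcal A$ of $a^N$ in $S^L$.

- A word is in $\mathcal F$ if its first $L$ letters form an element of $\mathcal A$ and have label $0$, and each prefix $x$ with $|x|\ge L$ satisfies $\gamma(x)\ge\varepsilon|x|$.
- A word is in $\mathcal B$ if its last $L$ letters form an element of $\mathcal A$ and have label $1$, and each suffix $x$ with $|x|\ge L$ satisfies $\gamma(x)\ge\varepsilon|x|$.

A *bridge* is a word in $\mathcal F\cap\mathcal B$. A *decomposition* of $w$ is a factorization
$$w=u\,b_1\cdots b_k\,v,\qquad k\ge0,\quad u\in\mathcal B,\quad v\in\mathcal F,\quad b_i\text{ bridges}.$$
We identify it with its nonempty set of cut points. A *circular decomposition* is a nonempty subset of $\mathbb Z/|w|\mathbb Z$ that cuts $w$, read on a circle, into bridges. A word is *indecomposable* if it has no decomposition. Let $\mathcal I$ be the set of indecomposable bridges.

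**Lemma 2.1.** *A word that has a decomposition has exactly one whose pieces are all indecomposable. The same holds for circular decompositions. In particular, each bridge is uniquely a product of elements of $\mathcal I$.*

*Proof.* A cut point is preceded by the labels $1^L$ and followed by $0^L$. So distinct cut points, even of different decompositions, are at least $2L$ apart. The class $\mathcal F$ is closed under taking prefixes of length at least $L$, and $\mathcal B$ under taking such suffixes. Hence the union of two decompositions is a decomposition, and there is a unique finest one.

By the same closure properties, a decomposition of one piece refines the whole decomposition. Conversely, a proper refinement decomposes some piece. So a decomposition is the finest one exactly when its pieces are indecomposable. ∎

Let $\delta>0$. Summing (2.3) along prefixes, the line $U$ of a word in $\mathcal F$ is within $e^K\sum_{j\ge L}e^{-\varepsilon j}$ of that of its first $L$ letters. The transposed statement holds for $\mathcal B$. Thus, for $N$ large and $\mathcal A$ small:

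> **(Shape)** After division by its norm, a word in $\mathcal F$ is $\delta$-close to a rank-one matrix with image $\mathbb Re$. A word in $\mathcal B$ is $\delta$-close to a rank-one matrix with kernel $\ker\varphi$. A bridge is $\delta$-close to $\pm e\varphi/\|e\varphi\|$.

We take $\delta$ small in terms of $e$ and $\varphi$ only. Then bridges preserve a narrow cone around $\mathbb Re$, and
$$c^k\prod_i\|b_i\|\le\|b_1\cdots b_k\|\le\prod_i\|b_i\|. \tag{2.4}$$

### 2.3. A finiteness bound

Call a word $x$ *slow* if $\gamma(x)<2\varepsilon|x|-R$. Call it *tame* if none of its prefixes or suffixes is slow.

**Lemma 2.2.** *There is a finite set $\mathcal E$ of unlabelled words such that the following hold for all large $N$.*

*(a) For every tame $x$ there are $f,f'\in\mathcal E$ such that $pxp'$ is a bridge whenever $p$ is close to $a^Nf$ with all labels $0$, and $p'$ is close to $f'a^N$ with all labels $1$. The required closeness does not depend on $x$. If $x$ is indecomposable, so is $pxp'$.*

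*(b) If $x$ is any word with $\varphi xe\ne0$, then for large $l$ every word close to $a^lxa^l$, with first $L$ labels $0$ and last $L$ labels $1$, is a bridge.*

*Proof.* (a) Constants here do not depend on $x$ or $N$. By irreducibility, choose $\mathcal E$ so that the rows $\varphi f$ span and the columns $fe$ span. For every $x$ there are then $f,f'\in\mathcal E$ with
$$|\varphi fxf'e|\ge c\|x\|.$$

Let $x'$ be the prefix of $x$ of length $j$. Tameness and (2.3) show that $|\varphi fx'|/\|x'\|$ and $|\varphi fx|/\|x\|$ differ by at most $Ce^{-2\varepsilon j}$. So $|\varphi fx'|\ge c\|x'\|$ for $j$ above a fixed constant. For bounded $j$ this also holds, since $\|x'\|\|x'^{-1}\|\le e^{Kj}$. Therefore
$$\|a^Nfx'\|\ge c\,\alpha^N\|x'\|,\qquad\|a^Nfxf'a^i\|\ge c\,\alpha^{N+i}\|x\|\quad(i\ge0).$$

Now use $\|a^i\|\le C\alpha^i$, (2.1) and (2.2). Every prefix $y$ of $a^Nfxf'a^N$ satisfies $\gamma(y)\ge2\varepsilon|y|-C$. Suffixes are treated symmetrically. Choose $N$ with $\varepsilon L\ge C+2$. By (2.2), small perturbations of the two outer words change these gaps by at most $2$, uniformly in $x$. So $pxp'$ is a bridge.

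The labels force every cut point of $pxp'$ to lie in $x$, at distance at least $L$ from both ends of $x$. A decomposition of $pxp'$ thus restricts to one of $x$.

(b) Prefixes of $a^l$ are handled as above. Since $\varphi a^lxa^ie=\alpha^{l+i}\varphi xe$, every longer prefix $y$ satisfies $\gamma(y)\ge2\varepsilon|y|-C_x$. This exceeds $\varepsilon|y|$ when $l$ is large. Suffixes are symmetric, and strict inequalities persist under perturbation. ∎

**Lemma 2.3.** *The set $\mathcal T$ of tame indecomposable words satisfies $\int_{\mathcal T}W\,dw<\infty$.*

*Proof.* Let $m_j$ be the integral of $W$ over the elements of $\mathcal I$ of length at most $j$. By Lemma 2.1 and (2.4),
$$(c^{|s|}m_j)^k\le\sum_{n\le kj}e^{-n\Lambda(s)}\mathbb E\|G_n\|^s=e^{o(k)}\qquad(k\to\infty).$$
So $m_j\le c^{-|s|}$ for all $j$, and $\int_{\mathcal I}W<\infty$.

For fixed $f,f'$, the map $(p,x,p')\mapsto pxp'$ of Lemma 2.2(a) is injective and measure preserving, and it takes values in $\mathcal I$ when $x\in\mathcal T$. Moreover $W(pxp')\ge cW(x)$. The admissible $p,p'$ form fixed sets of positive measure. Summing over $f,f'$ proves the lemma. ∎

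### 2.4. The mass gap

A time $t$ is *good* for $w$ if there is no slow subword $w[i,j]$ with $i\le t\le j$. For a word read on a circle, use arcs of length at most $|w|$ instead of subwords. Consider the following property.

> **(G$_s$)** There are $\varepsilon,R,C,c>0$ such that, outside a set of $W$-weight at most $Ce^{-cn}$, every word $w$ of length $n$ has a set $T$ of at least $n/3$ good times with this property: if any nonempty subset of $T$ cuts $w$ into pieces $w_1,\dots,w_k$, then
> $$W(w)\le C^k\prod_iW(w_i). \tag{2.5}$$
> The same holds on the circle, with $W^\circ$ measuring the exceptional set and replacing $W$ on the left of (2.5).

Decreasing $\varepsilon$ preserves (G$_s$), so we may assume $\varepsilon\le\varepsilon_0$.

**Proposition 2.4.** *Assume (G$_s$), and take $N$ large and $\mathcal A$ small. Then:*

> **(M$_s$)** *The indecomposable words of length $n$ have $W$-weight $O(e^{-cn})$. The words of length $n$ with no circular decomposition have $W^\circ$-weight $O(e^{-cn})$.*

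*Proof.* Let $t<t'$ be good times. Then $x=w[t,t']$ is tame.

Suppose $x$ has a decomposition $ub_1\cdots b_kv$. A suffix $y$ of $w[0,t]u$ that is longer than $u$ contains the time $t$. Hence $\gamma(y)\ge2\varepsilon|y|-R\ge\varepsilon|y|$, and so $w[0,t]u\in\mathcal B$. Likewise $v\,w[t',n]\in\mathcal F$. Thus $w$ is decomposable. On the circle, the same argument shows that the arc complementary to $b_1\cdots b_k$ is a bridge.

So, for the words considered in (M$_s$), every piece between two good times lies in $\mathcal T$.

By Lemma 2.3, choose an integer $M$ with $C\int_{\mathcal T,\,|x|\ge M}W\le\frac12$, where $C$ is the constant in (2.5). Cut a nonexceptional word at $k=\lfloor n/(3M)\rfloor$ times, taking every $M$-th element of $T$. Apply (2.5) and sum over the possible lengths of the pieces. The total weight of the nonexceptional indecomposable words is at most
$$C^2\,2^{-(k-1)}\Big(\sum_{m\le n}e^{-m\Lambda(s)}\mathbb E\|G_m\|^s\Big)^2=2^{-k}e^{o(n)}.$$
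On the circle the corresponding bound is $n2^{-k}$. ∎

## 3. Verification of (G$_s$)

The Vitali covering lemma gives, on a line or a circle:

> **(V)** The number of times that are not good is at most four times the total length of some family of disjoint slow intervals.

### 3.1. Nonnegative $s$, in any dimension

**Proposition 3.1.** *If $\mu$ is SIP and $s\ge0$, then (G$_s$) holds.*

*Proof.* We first show that, for some $\varepsilon,c>0$,
$$\int_{|w|=m,\ \gamma(w)\le2\varepsilon m}W\,dw\le Ce^{-cm}. \tag{3.1}$$

For $s=0$ this is classical. The top Lyapunov exponent is simple, and $\frac1m\log\|G_m\|$ concentrates exponentially around it [LP, BQ]. Upper deviations of $\frac1m\log\|\wedge^2G_m\|$ are exponentially unlikely by subadditivity.

For $s>0$ we use the following result of [GL, §§2–3]. There is a probability $\mathbb Q^s$ on $S^{\mathbb N}$ whose $m$-th marginal has density comparable to $W$, uniformly in $m$, and for which the top Lyapunov exponent is simple. (The order of multiplication is immaterial for our integrals.) It follows that
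$$e^{-m\Lambda(s)}\,\mathbb E\|\wedge^2G_m\|^{s/2}=\int_{|w|=m}We^{-s\gamma/2}\,dw\longrightarrow0.$$
This sequence is submultiplicative, so it decays exponentially. Markov's inequality gives (3.1).

Let $T$ be the set of all good times. Inequality (2.5) holds with $C=1$ by submultiplicativity. On the circle we also use $\rho\le\|\cdot\|$ and the invariance of $\rho$ under rotation of the word.

If $|T|<n/3$, then by (V) there are disjoint slow intervals of total length at least $n/6$. Each has length greater than $R/(2\varepsilon)$. So they cut $w$ into at most $4\varepsilon n/R+1$ pieces, in at most $e^{\eta(R)n+o(n)}$ possible ways, where $\eta(R)\to0$ as $R\to\infty$.

Bound the weight of the slow pieces by (3.1), and that of the other pieces of length $m$ by $Ce^{cm/12}$. The exceptional weight is at most
$$e^{\eta(R)n+o(n)}\,C^{4\varepsilon n/R+1}\,e^{-cn/12}.$$
This is exponentially small when $R$ is large. ∎

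### 3.2. Negative $s$, up to the freezing point

For $s<0$, submultiplicativity goes in the wrong direction. We use hyperbolic geometry instead.

**Proposition 3.2.** *If $\mu$ is supported on $\mathrm{SL}_2(\mathbb R)$ and $s_c<s<0$, then (G$_s$) holds.*

*Proof.* Let $o$ be the point of the hyperbolic plane fixed by $\mathrm{SO}(2)$. Then $\gamma(g)=2\log\|g\|=d(o,go)$, and $\tau(g)=2\log\rho(g)$ is the translation length. A word $w$ of length $n$ defines a path $z_j=w[0,j]o$ with steps of size at most $K$.

**Step 1: words of small displacement are rare.** For $t<0$, supermultiplicativity gives $\mathbb E\|G_m\|^t\le e^{m\Lambda(t)}$. In particular,
$$\int_{|w|=m}W\,dw\le1. \tag{3.2}$$
Since $s>s_c$, there is $s'<s$ with $\Lambda(s')<\Lambda(s)$. Markov's inequality at $s'$ gives $\kappa\in(0,K]$ and $c>0$ such that
$$\mathbb P(\gamma(G_m)\le2\kappa m)\le e^{m(|s'|\kappa+\Lambda(s'))}\le e^{m(\Lambda(s)-c)}\qquad(m\ge1). \tag{3.3}$$
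Since $\|g\|\ge\rho(g)\ge1$, these words have weight at most $e^{-cm}$, for both $W$ and $W^\circ$.

**Step 2: on the circle, we may assume $\tau(w)>\kappa n$.** As in [BMSS], we compare $\tau(w)$ with the displacement of a rotation of $w$.

Write $w=kDk'$ with $k,k'\in\mathrm{SO}(2)$ and $D=\operatorname{diag}(\beta,\beta^{-1})$, $\beta\ge1$. The midpoint of $[z_0,z_n]$ is $x=kD^{1/2}o$. Conjugating $w$ by $kD^{1/2}$ gives
$$D^{1/2}k'kD^{1/2}=\begin{pmatrix}\beta\cos\theta&-\sin\theta\\ \sin\theta&\beta^{-1}\cos\theta\end{pmatrix}.$$
Its norm is at most $|\operatorname{tr}w|+1\le3\rho(w)$. Thus $d(x,wx)\le\tau(w)+2\log3$.

A path of length at most $Kn$ passes within $O(\log n)$ of each point of the geodesic joining its endpoints [BH, III.H.1.6]. So $d(z_j,wz_j)\le\tau(w)+O(\log n)$ for some $j$. The left side is $\gamma$ of the rotation of $w$ at $j$. By (3.3), the words with $\tau(w)\le\kappa n$ have $W^\circ$-weight at most $ne^{-cn}$ for large $n$. We discard them.

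**Step 3: cutting along a geodesic.** Choose $r\ge K$ with $K/\cosh(r-K)\le\kappa$. At distance $t$ from a geodesic line or segment, nearest-point projection multiplies lengths by at most $1/\cosh t$. So a step with an endpoint at distance greater than $r$ moves the projection by at most $\kappa$.

In the linear case let $J=[z_0,z_n]$, of length $\ell=\gamma(w)$.

In the circular case, $\tau(w)>\kappa n$ forces some $z_j$ to be within $r$ of the axis of $w$. Rotate $w$ so that $j=0$. This costs a factor $n$ in the estimates. Let $J$ be the segment of the axis between the projections of $z_0$ and $z_n$, of length $\ell=\tau(w)$.

In both cases the weight of $w$ is $e^{s\ell/2-n\Lambda(s)}$. Identify $J$ with $[0,\ell]$, and let $\pi_j$ be the projection of $z_j$ to $J$. Call $j$ *near* if $d(z_j,J)\le r$. The times $0$ and $n$ are near, with $\pi_0=0$ and $\pi_n=\ell$.

Let $H\ge K+2r$ be a large constant. Put $t_0=0$. Let $t_{i+1}$ be the first near time $t>t_i$ with $\pi_t\ge\pi_{t_i}+H$, or $n$ if there is none. Stop on reaching $n$. This cuts $w$ into $k\le Kn/H+1$ *stretches*. Their increments $\Delta=\pi_{t_{i+1}}-\pi_{t_i}$ are nonnegative and sum to $\ell$. All but possibly the last are at least $H$.

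Consider a stretch $x$ of length $m$. Looking at its last near time before the end gives $\Delta\le H+K+\kappa m$. Therefore
$$\gamma(x)\le\Delta+2r\le2H+\kappa m.$$
The first inequality shows that the weight of $w$ is at most $e^{|s|rk}\prod W(x)$, the product being over stretches. Call $x$ *long* if $m>M:=2H/\kappa$. By the second inequality, long stretches satisfy $\gamma(x)\le2\kappa m$.

Put $\eta=\kappa/(8K)$. By (3.2) and (3.3), the words whose long stretches have total length at least $\eta n/20$ have weight at most
$$n\sum_{k\le Kn/H+1}\binom n{k-1}e^{|s|rk}e^{-c\eta n/20}.$$
The constants $r,c,\eta$ do not depend on $H$. Fix $H$ so large that this bound is exponentially small, and discard these words.

**Step 4: the remaining words have many good times.** Colour red the letters of the long stretches and of the last stretch. For large $n$ there are at most $\eta n/10$ red letters. Every non-red stretch of length $m$ has $\Delta\ge H\ge\kappa m/2$. In the circular case, extend the path and its stretches periodically along the axis.

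Let $y$ be an interval of length $l$ with at most $\eta l$ red letters. Remove the incomplete stretches at its ends, which contain at most $2M+\eta l$ of its letters. What remains is a union of stretches with at least $l-2M-\eta l$ non-red letters. Hence
$$\gamma(y)\ge\frac\kappa2(l-2M-\eta l)-2r-K(2M+\eta l)\ge\frac\kappa4\,l-R,$$
where $R=(\kappa+2K)M+2r$.

Take $\varepsilon=\kappa/8$. Every slow interval then has a proportion of red letters greater than $\eta$. By (V), at most $4n/10$ times are not good. Let $T$ be the set of good times that are followed by a non-red letter. Then $|T|\ge n/2$.

Finally, if $t\in T$ and $t_i\le t<t_{i+1}$, then $z_t$ is within $r+KM$ of the point $\pi_{t_i}$ of $J$. These points are monotone in $t$. So any cutting at times of $T$ into pieces $w_1,\dots,w_k$ satisfies
$$\sum_i\gamma(w_i)\le\ell+2k(r+KM).$$
Since $s<0$, this gives (2.5). ∎

## 4. From the mass gap to exact asymptotics

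**Proposition 4.1.** *If $\mu$ is SIP and (M$_s$) holds, with parameters chosen as in Section 2, then $s$ is regular.*

*Proof.* **Step 1: the operator.** Consider the affine space of complex symmetric $d\times d$ matrices $X$ with $\varphi X\varphi^T=1$. Let $\Omega$ be its open Euclidean unit ball centred at $X_0=ee^T$. Let $\Omega'$ be the concentric closed ball of radius $\frac12$, and $Y$ the set of real points of $\Omega'$.

For a bridge $b$, and words $u\in\mathcal B$ and $v\in\mathcal F$, put
$$j(b,X)=\varphi bXb^T\varphi^T,\qquad b\cdot X=\frac{bXb^T}{j(b,X)},\qquad X_v=\frac{vv^T}{|\varphi v|^2},$$
and let $m(u,X)$ be the eigenvalue of largest modulus of $uXu^T$. By (Shape), with $\delta$ small:

- $j(b,X)/(\varphi be)^2$ and $m(u,X)/|ue|^2$ are holomorphic on $\Omega$, within $\frac12$ of $1$, and positive at real points;
- $X\mapsto b\cdot X$ maps $\Omega$ into $\Omega'$, with derivative of norm at most $\frac12$;
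- $X_v\in Y$, and $|\varphi be|$, $|ue|$, $|\varphi v|$ are comparable to $\|b\|$, $\|u\|$, $\|v\|$.

The function $j$ is a multiplicative cocycle. For a product $g$ of bridges,
$$\|ugv\|^2=m(u,g\cdot X_v)\,j(g,X_v)\,|\varphi v|^2. \tag{4.1}$$
The map $X\mapsto g\cdot X$ has a unique fixed point $X_g$, which lies in $Y$. Applying (4.1) to $g^l$ and taking $l$-th roots gives $j(g,X_g)=\rho(g)^2$.

On the Bergman space $A^2(\Omega)$ define
$$\mathcal L_{z,\zeta}f(X)=\int_{\mathcal I}\zeta^{|b|}\,j(b,X)^{z/2}\,f(b\cdot X)\,db.$$
We use a standard fact [Rue, BJ]. If $T:\Omega\to\Omega'$ is holomorphic with fixed point $X_T$, and $p$ is bounded and holomorphic, then $f\mapsto p\cdot(f\circ T)$ is trace class. Its trace norm is at most $C\sup|p|$, and its trace is $p(X_T)/\det(1-T'(X_T))$.

Let $\zeta_0=e^{-\Lambda(s)}$. Both $|\log\|w\||$ and $|\log\rho(w)|$ are $O(|w|)$. So (M$_s$) makes $\mathcal L_{z,\zeta}$ a holomorphic family of trace class operators on a domain
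$$\mathcal D=\{|\operatorname{Re}z-s|<c',\ |\zeta|<\zeta_0e^{c'}\}.$$
The other integrals over indecomposable words below are holomorphic on $\mathcal D$ for the same reason.

**Step 2: the leading eigenvalue.** Let $z$ be real and $\zeta>0$. Contraction gives bounded distortion: $\log j(g,X)-\log j(g,X_0)$ is bounded on $\Omega$, uniformly over products $g$ of bridges. Hence there is $r=r(z,\zeta)>0$ such that
$$|\mathcal L^k1|\le Cr^k\ \text{ on }\Omega,\qquad\mathcal L^k1\ge C^{-1}r^k\ \text{ on }Y, \tag{4.2}$$
with $C$ independent of $k$ and $\zeta$. By Montel's theorem, the Cesàro means of $r^{-k}\mathcal L^k1$ have a limit point $h$. It satisfies $\mathcal Lh=rh$, and $h>0$ on $Y$.

For $t\in\mathbb R$, $|\omega|=1$ and any $f$, we have $|\mathcal L^k_{z+it,\omega\zeta}f|\le C_fr^k$ on $Y$. A holomorphic function that vanishes on $Y$ is zero. So all these operators have spectral radius at most $r$, and no Jordan block at $r$.

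The eigenvalue $r$ of $\mathcal L_{z,\zeta}$ is simple. Indeed, let $f$ be the real or imaginary part on $Y$ of an eigenfunction. Let $f/h$ attain its maximum at $X$ and its minimum at $X'$. It takes the same values at $g\cdot X$ and $g\cdot X'$, respectively, for almost every $g\in\mathcal I^k$. These points are at distance at most $2^{-k}$, so $f/h$ is constant.

Thus $r(z,\zeta)$ is analytic. Since $r(z,\theta\zeta)\le\theta\,r(z,\zeta)$ for $0<\theta\le1$, we have $\partial_\zeta r>0$.

**Step 3: if $(t,\omega)\ne(0,1)$, then $r$ is not an eigenvalue of $\mathcal L_{z+it,\omega\zeta}$.** Suppose $f$ is an eigenfunction, and let $|f/h|$ attain its maximum over $Y$ at $X$. Equality in the triangle inequality gives
$$\omega^{|g|}\,j(g,X)^{it/2}\,(f/h)(g\cdot X)=(f/h)(X)$$
for almost every bridge $g$.

Put $\chi(x)=\varphi xe$. If $\chi(x)\ne0$, then by Lemma 2.2(b) and continuity the identity holds for $g=a^lxa^l$ with $l$ large. As $l\to\infty$, we have $g\cdot X\to X_0$ and $j(g,X)\sim\alpha^{4l}\chi(x)^2$. Dividing by the identity for the empty word $x$ gives
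$$\omega^{|x|}|\chi(x)|^{it}=1\qquad\text{whenever }\chi(x)\ne0. \tag{4.3}$$

By strong irreducibility, neither the orbit of $e$ nor that of $\varphi$ lies in a finite union of proper subspaces.

If $t=0$ and $\omega\ne1$, fix a letter $g$. By (4.3), $\chi(x)\chi(gx)=0$ for all $x$. So the orbit of $e$ lies in $\ker\varphi\cup\ker(\varphi g)$, a contradiction.

If $t\ne0$, take $y,y'$ with $\chi(y)\chi(y')\ne0$, and put
$$\theta_l=\frac{\chi(ya^ly')}{\chi(y)\,\alpha^l\,\chi(y')}.$$
Then $\theta_l\to1$, and $|\theta_l|^{it}=1$ for large $l$ by (4.3). Hence $\theta_l=1$ for large $l$. The sequence $\theta_l-1$ satisfies the linear recurrence given by the characteristic polynomial of the invertible matrix $a/\alpha$. Running it backwards gives $\theta_0=1$.

So, if $\chi(y)\ne0$, the orbit of $e$ lies in $\ker\varphi\cup\ker(\varphi y-\chi(y)\varphi)$. This forces $\varphi y=\chi(y)\varphi$. The orbit of $\varphi$ therefore lies in $\mathbb R\varphi\cup e^\perp$, again a contradiction.

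**Step 4: generating functions.** Write $Z_n(z)=\mathbb E\|G_n\|^z$ and $Z_n^\circ(z)=\mathbb E\rho(G_n)^z$. Integrating over indecomposable $u\in\mathcal B$ and $v\in\mathcal F$, define
$$\psi(X)=\int\zeta^{|u|}m(u,X)^{z/2}\,du,\qquad\nu(f)=\int\zeta^{|v|}|\varphi v|^zf(X_v)\,dv.$$
Lemma 2.1 and (4.1) give, for small $\zeta$,
$$\sum_nZ_n(z)\zeta^n=A(z,\zeta)+\sum_{k\ge0}\nu(\mathcal L^k\psi)=A(z,\zeta)+\nu\big((1-\mathcal L)^{-1}\psi\big). \tag{4.4}$$
Here $A$ is the contribution of the indecomposable words, and it is holomorphic on $\mathcal D$.

For $z=s$ and $0<\zeta<\zeta_0e^{c'}$, the first equality holds as an identity of positive series. By (4.2), $\nu(\mathcal L^k\psi)\asymp r^k$, locally uniformly in $\zeta$. The left side has radius of convergence $\zeta_0$. Hence
$$r(s,\zeta_0)=1,$$
and (4.4) is comparable to $(1-r(s,\zeta))^{-1}$ as $\zeta\uparrow\zeta_0$.

Next put $P_k(z,\zeta)=\int_{\mathcal I^k}\zeta^{|g|}\rho(g)^z\,dg$. A word of length $n$, with one of the $k$ points of its finest circular decomposition marked, corresponds to a point of $\mathbb Z/n\mathbb Z$ and an element of $\mathcal I^k$ of length $n$. Therefore
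$$\sum_{n\ge1}\frac{Z_n^\circ(z)}n\zeta^n=A^\circ(z,\zeta)+\sum_{k\ge1}\frac{P_k(z,\zeta)}k,$$
with $A^\circ$ holomorphic on $\mathcal D$. The trace formula and bounded distortion give
$$|P_k-\operatorname{tr}\mathcal L^k|\le C\,2^{-k}\,r(\operatorname{Re}z,|\zeta|)^k.$$
Shrink $\mathcal D$ so that $r<3/2$ there. Then, for a function $E$ holomorphic on $\mathcal D$,
$$\exp\Big(-\sum_{n\ge1}\frac{Z_n^\circ(z)}n\zeta^n\Big)=e^{E(z,\zeta)}\det(1-\mathcal L_{z,\zeta}). \tag{4.5}$$

**Step 5: moments.** By Steps 2–4, when $z=s$ the determinant has exactly one zero in $|\zeta|\le\zeta_0$. This zero is $\zeta_0$, it is simple, and (4.4) has a simple pole there. For $z$ near $s$, the zero continues holomorphically as the only zero $\zeta(z)$ in a slightly larger disc.

Apply Cauchy's formula to (4.4) and to the logarithmic derivative of (4.5). Uniformly for complex $z$ near $s$,
$$Z_n(z)=C(z)\zeta(z)^{-n}(1+O(e^{-cn})),\qquad Z_n^\circ(z)=\zeta(z)^{-n}(1+O(e^{-cn})), \tag{4.6}$$
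where $C$ is holomorphic and $C(s)>0$. In particular, $\Lambda(z)=-\log\zeta(z)$ is analytic near $s$.

When $z=s+it$ with $t\ne0$, there is no zero in $|\zeta|\le\zeta_0$. So, uniformly for $t$ in any compact subset of $\mathbb R\setminus\{0\}$,
$$|Z_n(s+it)|+|Z_n^\circ(s+it)|=O(e^{n(\Lambda(s)-c)}), \tag{4.7}$$
with $c>0$ depending on that subset.

**Step 6: tails.** Let $V_n$ be $\log\|G_n\|$ or $\log\rho(G_n)$. Let $\mathbb E_n$ denote expectation after tilting by $e^{sV_n}$. By (4.6), the tilted variance of $V_n$ is $n\Lambda''(s)+O(1)$. If it were bounded, then $|\mathbb E_ne^{itV_n}|\ge\frac12$ for some fixed small $t\ne0$, contradicting (4.7). So $\sigma^2:=\Lambda''(s)>0$.

Put $q=\Lambda'(s)$ and $\phi_n(t)=\mathbb E_ne^{it(V_n-nq)}$. By (4.6), $\phi_n(t/\sqrt n)\to e^{-\sigma^2t^2/2}$, and $|\phi_n(t)|\le Ce^{-n\sigma^2t^2/4}$ for small $|t|$. With (4.7), Fourier inversion gives
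$$\sigma\sqrt{2\pi n}\;\mathbb E_nf(V_n-nq)\longrightarrow\int f$$
for every continuous integrable $f$ with compactly supported Fourier transform.

An integrable function of bounded variation lies between two such functions with arbitrarily close integrals [Va]. So, for $s\ne0$, the limit also holds for $f(y)=e^{-sy}\mathbf 1_{\{sy\ge0\}}$, whose integral is $1/|s|$. Finally,
$$\mathbb P(sV_n\ge snq)=e^{-snq}\,\mathbb E[e^{sV_n}]\;\mathbb E_nf(V_n-nq).$$
This proves (1.1). ∎

**Proof of Theorems A and B.** Propositions 3.1 and 2.4 give (M$_s$) for $s\ge0$. Property (M$_0$) implies (M$_s$) for $s$ near $0$, with the same bridges, because the weights change by at most $e^{C|s|n}$. Proposition 4.1 now gives Theorem B.

On $\mathrm{SL}_2(\mathbb R)$, the inequality $\Lambda''(0)>0$ implies $s_c<0$. Propositions 3.2, 2.4 and 4.1 cover the remaining range $s_c<s<0$. ∎

## 5. Proof of Theorem C

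The examples use a parabolic letter, as in [MQ], and follow the mechanism of Hofbauer's potentials [Ho]. Let
$$u=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad h=\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
Consider finitely supported measures on positive multiples of $u$ and $h$, with both types present. They are SIP. Let $A(s)=\sum_\beta\mu(\{\beta u\})\beta^s$ and $B(s)=\sum_\beta\mu(\{\beta h\})\beta^s$.

The words $u^n$ and $h^n$ show that, for $s<0$,
$$\Lambda(s)\ge\max\{\log A(s),\ \log B(s)+s\log3\}. \tag{5.1}$$
The top left entry of $u^{n_1}h\cdots u^{n_k}h\,u^{n'}$ is at least $\prod_i(2+n_i)$. Summing over $k$ and the $n_i$ gives
$$\frac{B(s)}{A(s)}\sum_{n\ge0}(2+n)^s<1\quad\Longrightarrow\quad\Lambda(s)=\log A(s). \tag{5.2}$$

**(a)** Take $\mu=p\delta_u+(1-p)\delta_h$ with $p=1/100$. By (5.1) and (5.2), $\inf\Lambda=\log p$ and $-\infty<s_c<-3$. Define
$$E_k(s,\zeta)=99^k\sum_{n_1,\dots,n_k\ge0}\zeta^{k+\sum n_i}\,\|u^{n_1}h\cdots u^{n_k}h\|^s.$$
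As a power series in $\zeta$, $\sum_kE_k(s,\zeta)$ has radius of convergence $pe^{-\Lambda(s)}$. For $s\in(s_c,-3)$, each $E_k(s,1)$ is finite, and $\sum_kE_k(s,1)=\infty$.

Let $X,Y$ be products, possibly empty, of blocks $u^nh$. Then $|Xe_1|\ge\|X\|/\sqrt2$ and $|(1,1)Y|\ge\|Y\|$. Since $u^nh\ge n\,e_1(1,1)$ entrywise,
$$\|Xu^nhY\|\ge\frac n5\,\|XhY\|.$$
Normalize the terms of $E_k(s,1)$ to a probability. Comparing $n_i=n$ with $n_i=0$ shows that $n_i=n$ has probability at most $Cn^{-3}$ for $n\ge1$. So the mean of $1+n_i$ is at most a constant $B_0$, uniformly in $i$, $k$ and $s\in(s_c,-3)$.

For $s'>s$ and $0<\zeta\le1$, Jensen's inequality now gives
$$E_k(s',\zeta)\ge E_k(s,1)\,2^{(s'-s)k}\,\zeta^{B_0k}.$$
Thus $\sum_kE_k(s',\zeta)$ diverges at $\zeta=2^{-(s'-s)/B_0}$. This means that
$$\Lambda(s')\ge\log p+(s'-s)\frac{\log2}{B_0}.$$
Letting $s\downarrow s_c$ gives $q_c\ge(\log2)/B_0>0$.

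**(b)** By the formula for $I$ on $[0,q_c]$, Fubini's theorem and supermultiplicativity,
$$\int_0^{q_c}e^{nI(q)}\,\mathbb P(\log\|G_n\|\le nq)\,dq\le\frac{e^{-n\Lambda(s_c)}\,\mathbb E\|G_n\|^{s_c}}{n|s_c|}\le\frac1{n|s_c|}.$$
Multiply by $\sqrt n$ and apply Fatou's lemma.

**(c)** For $1\le j\le N$, take the letter $e^{-bj}u$ if $j$ is odd and $e^{-bj}h$ if $j$ is even, with probability proportional to $e^{-3bj^2/2}$. At $s=-3k$, the contribution of letter $j$ to $A+B$ is proportional to $e^{-3b(j-k)^2/2}$.

Take $b$ large. For odd $k\le N$, (5.2) gives $\Lambda=\log A$ near $-3k$. For even $k\le N$, (5.1) gives $\Lambda>\log A$ at $-3k$. By the identity theorem, $\Lambda$ has a singular point in each of the $N-1$ intervals between these values. ∎

## 6. Proof of Theorem D

Notation in this section is independent of the previous ones. In particular, $s$ and $t$ are letters.

We build products with two separate cancellation mechanisms. For both to operate throughout a circular word, a string must be copied all the way around the circle. This leaves exponentially many choices of string when the length is even, and far fewer when it is odd.

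### 6.1. A parity obstruction

Let $m=7^4$, and use the uniform measure on the alphabet $\{a_1,\dots,a_m,b_1,\dots,b_m,s,t\}$. Read a word $w$ of length $n$ on a circle.

The *block* of an occurrence of $s$, respectively $t$, is the maximal arc centred there of the form
$$a_{i_1}\cdots a_{i_j}\,s\,b_{i_j}\cdots b_{i_1},\qquad\text{respectively}\qquad b_{i_1}\cdots b_{i_j}\,t\,a_{i_j}\cdots a_{i_1}\qquad(j\ge0).$$
The $s$-blocks are disjoint from one another, and so are the $t$-blocks. Let $k_1$ and $k_2$ be the sums of $j$ over the $s$-blocks and over the $t$-blocks.

Draw an arrow from each letter in the left half of a block to its mirror image. Each position emits at most one arrow and receives at most one. The number of positions receiving none is
$$f(w)=n-k_1-k_2.$$
Call the $m^j$ words $a_{i_1}\cdots a_{i_j}\,s\,b_{i_j}\cdots b_{i_1}\,t$ of length $2j+2$ *special*.

**Lemma 6.1.** *If $n$ is odd, at most $6^nm^{n/4}$ words of length $n$ have $f(w)\le n/4$.*

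*Proof.* We first show that the arrows form no cycle. An arrow jumps forward over exactly one *separator* ($s$ or $t$), and is the reflection in it. A cycle would lift to an infinite chain $j_0<j_1<\cdots$ in the periodic word, with $j_l=2c_l-j_{l-1}$, where $c_1<c_2<\cdots$ are all the separators after $j_0$.

Along this chain $s$ and $t$ alternate. So the number of separators in a period is even, say $2h$, and $c_{l+2h}=c_l+n$. For every $l$,
$$j_{2h(l+1)}-j_{2hl}=2\sum_{i=1}^h(c_{2i}-c_{2i-1}).$$
Since $c_{2hl}<j_{2hl}<c_{2hl+1}$ for all $l\ge1$, this even constant equals $n$. That is a contradiction.

Now record, for each position, its type ($a$, $b$, $s$ or $t$) and whether it receives an arrow. There are at most $6^n$ records, and a record determines the arrows. As there are no cycles, all indices are determined by those at positions receiving no arrow. ∎

**Lemma 6.2.** *Let $\Phi$ be a real function on words, and let $\xi_0<\xi_1$. Suppose that, for large $n$, special words of length $n$ have $\Phi\le\xi_0n$, and that $\Phi(w)<\xi_1n$ implies $f(w)\le n/4$. Then $\Phi/n$ satisfies no LDP.*

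*Proof.* Put $c_0=\log(2m+2)$. The special words and Lemma 6.1 give
$$\limsup_n\tfrac1n\log\mathbb P(\Phi/n\le\xi_0)\ge\log49-c_0,$$
$$\liminf_n\tfrac1n\log\mathbb P(\Phi/n<\xi_1)\le\log42-c_0.$$
The closed set $(-\infty,\xi_0]$ lies in the open set $(-\infty,\xi_1)$. An LDP would therefore make the first limit at most the second. ∎

### 6.2. Ping-pong

**Lemma 6.3.** *Given a finite set of rank-one matrices $E$ and a finite set of matrices $M$, there is $c>0$ with the following property. If $E_jM_jE_{j+1}\ne0$ for all $j\in\mathbb Z/l\mathbb Z$, and $\tilde E_j,\tilde M_j$ are within $c$ of $E_j,M_j$, then*
$$\rho(\tilde E_1\tilde M_1\cdots\tilde E_l\tilde M_l)\ge c^l.$$

*Proof.* Take narrow cones around the images of the matrices $E$. For small $c$, the matrix $\tilde E_j\tilde M_j$ maps the cone of $E_{j+1}$ into that of $E_j$, and multiplies the lengths of its vectors by at least $c$. Iterate around the cycle. ∎

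Choose $m+3$ conjugates in $\mathrm{SL}_2(\mathbb Z)$ of one hyperbolic matrix of positive trace, with all their eigenlines distinct. Fix an integer $D\ge1$. Let $x_1,\dots,x_m,p$ be the $N$-th powers of the first $m+1$ conjugates, and let $R$ be their common spectral radius. Let $y,z$ be the $DN$-th powers of the last two, with spectral radius $R^D$. We take $N$ large. The constants $c,C$ below do not depend on $N$.

If $g$ is one of these generators or its inverse, then $g/\rho(g)$ converges as $N\to\infty$ to the projection onto its attracting line $g^+$ along its repelling line $g^-$. The cone argument of Lemma 6.3, applied to words and their inverses, gives the usual estimates for a reduced word $A=g_1\cdots g_l$ in the generators:

- $c^l\prod\rho(g_i)\le\|A\|\le C^l\prod\rho(g_i)$;
- $A/\|A\|$ is close to a rank-one matrix with image $g_1^+$ and kernel $g_l^-$, uniformly in $A$ as $N\to\infty$;
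- if $A$ is cyclically reduced and $N$ is large, then $\log\rho(A)\ge l$.

### 6.3. Proof of Theorem D(a)

Let $D=d-1\ge2$, and let $\pi$ be the representation on $\operatorname{Sym}^D\mathbb R^2\cong\mathbb R^d$. For any $2\times2$ matrix $A$, let $d\pi(A)$ be the induced derivation, so that $d\pi(A)w^D=D\,(Aw)\,w^{D-1}$.

The $\mathrm{SL}_2$-invariant nondegenerate form given by $\langle v^D,w^D\rangle=\det(v,w)^D$ satisfies
$$\langle v^D,d\pi(A)w^D\rangle=D\det(v,w)^{D-1}\det(v,Aw). \tag{6.1}$$
Let $g^*$ be the inverse transpose of $g$ with respect to this form. The map $g\mapsto g^*$ is an involutive automorphism that fixes $\pi(\mathrm{SL}_2)$, and $\rho(g^*)=\rho(g^{-1})$.

Put $\hat z=d\pi(z)^*=d\pi(z^{-1})^{-1}$, and assign matrices to the letters by
$$a_i=\pi(x_i),\qquad b_i=\pi(p^{-1}x_i^{-1}p),\qquad s=d\pi(y)\,\pi(p),\qquad t=\pi(p)^{-1}\hat z.$$
Their determinants are positive. The required measure is obtained by rescaling them to determinant $1$. Rescaling does not affect
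$$\Phi(w)=\log_R\big(\rho(w)\rho(w^{-1})\big)=\frac{\lambda_1(w)-\lambda_d(w)}{\log R},$$
so we compute with the unscaled matrices.

**Zariski density.** The Zariski closure of the rescaled semigroup is a group. It contains $\pi(\mathrm{SL}_2)$, because it contains $a_1$ and $a_2$. So it also contains a multiple of $d\pi(y)$.

In the basis $(y^+)^j(y^-)^{D-j}$, the matrix $d\pi(y)$ is diagonal, with entries $\beta_j=jR^D+(D-j)R^{-D}$. The ratios $\beta_{j+1}/\beta_j$ are pairwise distinct. The Lie algebra of the closure contains the raising and lowering operators of $\mathfrak{sl}_2$, and is invariant under conjugation by $d\pi(y)$. It therefore contains all the matrix units in positions $(j,j\pm1)$. These generate $\mathfrak{sl}_d$.

**Lower bound for $\rho(w)$.** An $s$-block of length $2j+1$ has product
$$d\pi(A)\,\pi(p),\qquad A=uyu^{-1},\quad u=x_{i_1}\cdots x_{i_j}, \tag{6.2}$$
and $c^{2j+1}R^{2j+D}\le\|A\|\le C^{2j+1}R^{2j+D}$.

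Replace every $s$-block by (6.2), expand the other letters, and cancel adjacent pairs $\pi(p)\pi(p)^{-1}$ on the circle. We obtain a circular product of at most $2n$ factors, of two kinds.

*Factors of the first kind* are the matrices $\pi(g)$ with $g\in\{x_i^{\pm1},p^{\pm1}\}$, and $\hat z$, for which we set $g=z$. After division by $R^D$, each converges as $N\to\infty$ to a rank-one matrix $E_g$. The image of $E_g$ is spanned by $(g^+)^D$, and its kernel is that of $\langle(g^-)^D,\cdot\rangle$. For $\hat z$, this follows from its eigenvalues $(jR^{-D}+(D-j)R^D)^{-1}$ on $(z^+)^j(z^-)^{D-j}$.

Two adjacent factors of the first kind never correspond to mutually inverse generators. Indeed, $z^{-1}$ does not occur, $p^{-1}$ is never followed by $p$, and a factor $p^{\pm1}$ survives between adjacent letters of types $a$ and $b$. So $E_gE_{g'}\ne0$ for adjacent factors $g,g'$.

*Factors of the second kind* are the matrices $d\pi(A)$. Here $A/\|A\|$ is close to one of finitely many rank-one matrices $A_0$, with
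$$\operatorname{im}A_0\in\{x_i^+,y^+\},\qquad\ker A_0\in\{x_i^+,y^-\}.$$
Both neighbours of such a factor are of the first kind. The left neighbour $g$ is $p$, $z$ or some $x_i$. The right neighbour $g'$ is $p$, $z$ or some $x_l^{-1}$. By (6.1), $E_g\,d\pi(A_0)\,E_{g'}\ne0$ provided that
$$g^-\ne\operatorname{im}A_0,\qquad g'^+\ne\ker A_0,\qquad g^-\ne g'^+.$$
The first two conditions always hold. The third fails only when $g=x_i$ and $g'=x_i^{-1}$, which maximality of the block excludes.

Lemma 6.3 therefore applies. Up to a total factor $c^n$, each letter outside the $s$-blocks contributes at least $R^D$, and each $s$-block of length $2j+1$ contributes at least $R^{2j+D}$. Thus
$$\rho(w)\ge c^nR^{Dn-(2D-2)k_1}. \tag{6.3}$$

**Lower bound for $\rho(w^{-1})$.** The automorphism $g\mapsto\pi(p)g^*\pi(p)^{-1}$ acts on the letters by
$$b_i\mapsto\pi(x_i^{-1}),\qquad a_i\mapsto\pi(px_ip^{-1}),\qquad t\mapsto d\pi(z)\pi(p)^{-1},\qquad s\mapsto\pi(p)\,d\pi(y)^*.$$
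This is the same construction with data $(x_i^{-1},p^{-1},z,y)$ in place of $(x_i,p,y,z)$, and with $a\leftrightarrow b$, $s\leftrightarrow t$. So (6.3) holds for $\rho(w^{-1})$, with $k_2$ in place of $k_1$.

**Conclusion.** Combining the two bounds gives, for large $N$,
$$\Phi(w)\ge2n+(2D-2)f(w)-\tfrac n6\ge\tfrac{11}6n+2f(w).$$
So $\Phi(w)<\frac73n$ implies $f(w)<n/4$.

A special word is one $s$-block followed by $t$. Up to rotation, it is also one $t$-block followed by $s$. By (6.2) and the symmetry above, both $\rho(w)$ and $\rho(w^{-1})$ are at most $C_N(CR)^n$. For $N$ large and fixed, special words thus have $\Phi\le\frac{13}6n$ for all large $n$.

By Lemma 6.2, $\Phi/n$ satisfies no LDP. By the contraction principle, neither does $\lambda(G_n)/n$. ∎

### 6.4. Proof of Theorem D(b)

Take $D=1$ in §6.2. Let $\mathrm{SL}_2(\mathbb Z)\times\mathrm{SL}_2(\mathbb Z)$ act on $\mathbb R^2\otimes\mathbb R^2$, and set
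$$a_i=(x_i,x_i),\qquad b_i=(p^{-1}x_i^{-1}p,\ p^{-1}x_i^{-1}p),\qquad s=(p,\ yp),\qquad t=(p^{-1}z,\ p^{-1}).$$

The Zariski closure contains the diagonal $\mathrm{SL}_2$, whose Lie algebra is maximal in $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. It also contains $s$, which does not normalize the diagonal. So it is $\mathrm{SL}_2\times\mathrm{SL}_2$. This group is connected and acts irreducibly, and $a_1$ is proximal. Hence the measure is SIP.

In the first coordinate, each $s$-block equals $p$. After this substitution, the circular word consists of symbols $x_i^{\pm1}$ and $z$, separated by powers of $p$. Suppose that two consecutive such symbols have $l$ blocks between them.

- If they are $x_i$ and $x_i^{-1}$, in this order, they are separated by $p^{l-1}$. Here $l\ne1$, by maximality of blocks.
- If they are $x_i^{-1}$ and $x_i$, they are separated by $p^{l+1}$.

So none of these symbols cancels. The cyclically reduced length of the first coordinate is therefore at least $n-2k_1-n_s$, where $n_s$ counts the letters $s$. Symmetrically, that of the second coordinate is at least $n-2k_2-n_t$.

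Spectral radii multiply under tensor products, and $f(w)\ge n_s+n_t$. Hence
$$\log\rho(w)\ge2f(w)-n_s-n_t\ge f(w).$$
For a special word, the two coordinates are conjugate to $z$ and $y$, so $\rho(w)$ is bounded. Lemma 6.2 applies with $\Phi=\log\rho$, $\xi_0=\frac18$ and $\xi_1=\frac14$. ∎

## References

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[BJ] O. Bandtlow, O. Jenkinson, Explicit eigenvalue estimates for transfer operators acting on spaces of holomorphic functions, *Adv. Math.* 218 (2008).

[BM] D. Buraczewski, S. Mentemeier, Precise large deviation results for products of random matrices, arXiv:1405.6505.

[BMSS] A. Boulanger, P. Mathieu, C. Sert, A. Sisto, Large deviations for random walks on Gromov-hyperbolic spaces, arXiv:2008.02709.

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[GL] Y. Guivarc'h, É. Le Page, Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions, arXiv:1204.6004.

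[HMM] P. Haïssinsky, P. Mathieu, S. Müller, Renewal theory for random walks on surface groups, *Ergodic Theory Dynam. Systems* 38 (2018).

[Ho] F. Hofbauer, Examples for the nonuniqueness of the equilibrium state, *Trans. Amer. Math. Soc.* 228 (1977).

[IV] D. Ioffe, Y. Velenik, Ballistic phase of self-interacting random walks, in *Analysis and Stochastics of Growth Processes and Interface Models*, Oxford University Press, 2008.

[Ke] H. Kesten, On the number of self-avoiding walks, *J. Math. Phys.* 4 (1963).

[LP] É. Le Page, Théorèmes limites pour les produits de matrices aléatoires, Lecture Notes in Math. 928, Springer, 1982.

[MQ] R. Mohammadpour, A. Quas, Non-unique equilibrium measures and freezing phase transitions for matrix cocycles for negative $t$, arXiv:2507.01148.

[Ru] T. Rush, Frostman dimension of Furstenberg measure for $\mathrm{SL}(2,\mathbb R)$ random matrix products, arXiv:2601.14061.

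[Rue] D. Ruelle, Zeta-functions for expanding maps and Anosov flows, *Invent. Math.* 34 (1976).

[Se] C. Sert, Large deviation principle for random matrix products, *Ann. Probab.* 47 (2019), 1335–1377.

[Va] J. Vaaler, Some extremal functions in Fourier analysis, *Bull. Amer. Math. Soc.* 12 (1985).

[XGL1] H. Xiao, I. Grama, Q. Liu, Precise large deviation asymptotics for products of random matrices, arXiv:1907.02456.

[XGL2] H. Xiao, I. Grama, Q. Liu, Large deviation expansions for the coefficients of random walks on the general linear group, arXiv:2010.00553.
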